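\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\done}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Non-uniqueness beyond the scaling threshold\\ for the semilinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} We prove that distributional solutions of $\Box u\pm|u|^{p-1}u=0$ on $\R^{1+d}$ are not determined by their Cauchy data when $d\ge3$ and $2<p<4$, or $d\ge5$ and $1<p<4$. The defocusing sign is included. Every weak solution in $C_tL^p_x$ can be modified inside an arbitrary open set of space-time, and there are non-zero solutions with compact support in space-time which belong to $C_tL^q_x$ for some $q>p$. For the 3D cubic equation they can be taken in $C_t(H^s_x\cap L^q_x)$, with any $s<\frac12$ and some $q>3$. Uniqueness therefore fails in a space that is sub-critical for the scaling. In three dimensions the thresholds $p=2$ and $s=\frac12$ are both sharp. The proof is a temporally intermittent convex integration, in which the concentration takes place in the retarded time of a light beam with two foci.

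\tableofcontents

\section{Introduction and main results}

\subsection{Background.}
This paper is about the Cauchy problem for the semilinear wave equation
\begin{equation}\label{NLW}
\left\{\begin{array}{l}
\Box u+N(u)=0,\qquad N(u)=\mu|u|^{p-1}u,\\
(u,\partial_tu)|_{t=0}=(u_0,u_1),
\end{array}\right.
\end{equation}
where $u:[0,T]\times\R^d\to\R$, $\Box=\partial_t^2-\Delta$ and $p>1$. The equation is defocusing if $\mu=1$ and focusing if $\mu=-1$. The main example is the conformally invariant cubic equation $(d,p)=(3,3)$.

The equation is invariant under $u(t,x)\mapsto\lambda^{2/(p-1)}u(\lambda t,\lambda x)$. The norms of $C_tL^q_x$ and $C_t\dot H^s_x$ are preserved by this scaling for
\begin{equation}\label{crit}
q=q_c:=\frac{d(p-1)}2,\qquad s=s_c:=\frac d2-\frac2{p-1}.
\end{equation}
These spaces are called critical. Larger exponents are sub-critical and smaller ones super-critical. For the 3D cubic equation, $q_c=3$ and $s_c=\frac12$.

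\subsection{Summary of existence and uniqueness results.}
The defocusing energy-subcritical equation has unique global solutions of finite energy \cite{Jo,GV}. Below the energy space, Lindblad and Sogge \cite{LS} determined the regularity needed for local well-posedness. For the 3D cubic equation it is $\dot H^{1/2}\times\dot H^{-1/2}$, and the solution is unique in the auxiliary space $L^4_{t,x}$. For ill-posedness of the defocusing equation at lower regularity, in the sense of bad dependence on the data, see \cite{CCT}.

Uniqueness without an auxiliary space is called unconditional, following Kato \cite{Ka}. For wave equations it was studied by Planchon \cite{Pl} and by Masmoudi and Planchon \cite{MP}. Weak-strong uniqueness under an energy inequality is treated by Struwe \cite{St}. For other equations, unconditional uniqueness is known to reach the critical space: $C_tL^3_x$ for the 3D Navier-Stokes equations \cite{FLT,LM}, and $C_t\dot H^{1/2}_x$ for the 3D cubic Schr\"odinger equation \cite{LZ}.

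\subsection{Statement of the problem.}
Equation \eqref{NLW} makes sense in distributions as soon as $u\in L^p_{\rm loc}$. In the focusing case, non-uniqueness can be produced from the blow-up of the associated ODE. An example we know from Lindblad \cite{Li} is $\sqrt2\,t^{-1}{\bf 1}_{\{|x|<t\}}$, which solves the 3D focusing cubic equation with zero data. It is bounded in $L^3_x$, but not continuous in $L^3_x$ at $t=0$. This mechanism is absent in the defocusing case.

Another line of work enlarges the notion of solution so as to give a meaning to a singular product. It begins with Christ \cite{Ch}, who treated Schr\"odinger equations in negative Sobolev spaces and remarked that his construction applies to wave equations. Recent results are due to Gismondi, Ma, Pathak and Radu \cite{GMPR} for the generalized KdV equations and to Peng \cite{Pe} for the 1D cubic Schr\"odinger equation. Closest to our subject, Qu and Zhang \cite{QZ} constructed non-trivial singular weak solutions of semilinear wave equations with zero data.

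We are interested in ordinary distributional solutions, for which $N(u)$ is an integrable function at every time. To our knowledge the following questions were open.

\begin{Question}\label{Q1}
Are the distributional solutions of the 3D defocusing cubic equation determined by their data? Do they obey finite speed of propagation? What is the threshold in the scale $C_tH^s_x$?
\end{Question}

\begin{Question}\label{Q2}
Does uniqueness for \eqref{NLW} hold in $C_tL^q_x$ whenever $q\ge p$ and the space is critical or sub-critical?
\end{Question}

We show that uniqueness and finite speed of propagation both fail, that the threshold is $s=\frac12$, and that the answer to Question \ref{Q2} is negative for both signs.

\subsection{Convex integration technique.}
Convex integration was brought to the Euler equations by De Lellis and Sz\'ekelyhidi \cite{DS}. Buckmaster and Vicol \cite{BV} used spatial intermittency to control a viscous term. Temporal intermittency was introduced by Cheskidov and Luo \cite{CL1,CL2}.

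Our starting point is the paper of Du and Li \cite{DL} on the 2D hyper-dissipative Navier-Stokes equations. There the perturbation is multiplied by a strongly concentrated function of time. Its nonlinear effect remains of order one on average, while a linear term which is otherwise too large becomes small in $L^1$. A temporal corrector then removes the difference between the concentrated nonlinear term and its average.

For the wave operator, concentration in $t$ is too expensive, because $\Box$ contains $\partial_t^2$. We concentrate instead in a retarded time $\phi$ which solves the eikonal equation. The building block is a pulse
\[
W=U(t,x)\,\tau^{1/p}g(\tau\phi),\qquad \tau\gg1 .
\]
An observer at a fixed point sees it for a time of order $\tau^{-1}$. If $U$ solves the transport equation of geometric optics, the main cost is that of creating the pulse and of removing it. We choose $\phi$ so that the rays focus in $k$ directions at one end of the beam and in $k$ other directions at the other end, and we switch the pulse on and off at the two foci. This gives
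\[
\|W\|_{C_tL^p_x}\sim1,\qquad \|\Box W\|_{C_tL^1_x}\lesssim\tau^{\frac1p-\frac k2}\log\tau .
\]
In three dimensions $k=1$. A wave train of frequency $\tau$ and amplitude one would then cost $\tau^{1/2}$, so the intermittency is essential.

Several ingredients are classical. Progressing waves whose fronts have two focal curves go back to Friedlander \cite{Fr}. We invert $\Box$ on a torus with Diophantine periods, in the manner of \cite{BD}. In Section \ref{S5} we replace a smooth source by a lattice of very small sources, which resembles the construction of Cioranescu and Murat \cite{CM}.

\subsection{Notations.}
We write $Z=(t,x)$, $\partial=(\partial_t,\nabla)$ and $\langle\partial f,\partial g\rangle=\partial_tf\,\partial_tg-\nabla f\cdot\nabla g$. The ball of radius $R$ about the origin of $\R^d$ is $B_R$. We set $\|f\|_{C_tL^q}=\sup_t\|f(t)\|_{L^q(\R^d)}$, and $\|f\|_{C^j}$ denotes the $C^j$ norm in space-time. Unless stated otherwise, the constants in $\lesssim$ depend only on $d$, $p$ and the exponent $a$ of Theorem \ref{main}. We shall use the elementary inequalities
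\begin{align}
|N(f+g)-N(f)|&\lesssim|g|\,(|f|+|g|)^{p-1},\label{el1}\\
|N(f+g)-N(f)-N(g)|&\lesssim|f|^{p-1}|g|+|f||g|^{p-1}.\label{el2}
\end{align}
The first is the mean value theorem. The second follows from it, since by symmetry one may assume $|g|\le|f|$.

\subsection{Main results.}

\begin{Definition}\label{weak}(Weak solution)
A function $u\in C([0,T];L^p_{\rm loc}(\R^d))$ is a weak solution of \eqref{NLW} with data $u_0,u_1\in\mathcal D'(\R^d)$ if, for all $\xi\in C^\infty_c([0,T)\times\R^d)$,
\[
\int_0^T\!\!\int_{\R^d}\big(u\,\Box\xi+N(u)\xi\big)\,dx\,dt=\langle u_1,\xi(0)\rangle-\langle u_0,\partial_t\xi(0)\rangle .
\]
\end{Definition}

We work in the two regimes
\[
\mathcal A_1:=\{(d,p):d\ge3,\ 2<p<4\},\qquad \mathcal A_2:=\{(d,p):d\ge5,\ 1<p\le2\}.
\]

\begin{Theorem}\label{main}(Main theorem)
Let $(d,p)\in\mathcal A_1\cup\mathcal A_2$ and $\mu=\pm1$. If $p\ge\frac d{d-2}$, fix also $1\le a<\frac{2p}{p+1}$. There are $q>p$ and $M>0$, depending only on $d,p,a$, with the following property.

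Let $\bar u$ be any weak solution, let $\Omega\Subset(0,T)\times\R^d$ be open, and let $\varphi\in C_c^\infty(\Omega)$ and $\varepsilon_*>0$. Then there is $v\in C(\R;L^p(\R^d))$, with compact support in $\Omega$, such that:

$(i)$ Weak solution: $\bar u+v$ is a weak solution with the same data as $\bar u$.

$(ii)$ Closeness: $\|v-\varphi\|_{C_tL^1}\le\varepsilon_*$, and
\[
\|v-\varphi\|_{C_tL^p}\le\big(M\,\|\Box\varphi+N(\bar u+\varphi)-N(\bar u)\|_{C_tL^1}\big)^{1/p}+\varepsilon_* .
\]

$(iii)$ Regularity: if $p\ge\frac d{d-2}$, then $(v,\partial_tv)\in C(\R;W^{1,a}\times L^a)$ and $\|\partial(v-\varphi)\|_{C_tL^a}\le\varepsilon_*$.

$(iv)$ Higher integrability: if $\bar u$ is locally Lipschitz, then $v\in C(\R;L^q(\R^d))$.
\end{Theorem}

\begin{Corollary}\label{strong}(Strong non-uniqueness)
Let $(d,p)\in\mathcal A_1\cup\mathcal A_2$, $\mu=\pm1$, and let $\Omega\Subset(0,T)\times\R^d$ be open and non-empty. Every weak solution coincides outside $\Omega$ with infinitely many other weak solutions, which can be taken arbitrarily close to it in $C_tL^p_x$. Moreover, for some $q>p$ there are non-zero weak solutions in $C_tL^q_x$ with compact support in $\Omega$.
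\end{Corollary}

Together with the uniqueness theorem of Appendix \ref{SA}, this determines two thresholds.

\begin{Corollary}\label{sharp}(Sharpness in three dimensions) Let $d=3$ and $\mu=\pm1$.

$(i)$ Let $1<p<4$. Weak solutions are unique in $C_tL^q_x$ for every $q>p$ if and only if $p\le2$.

$(ii)$ Let $p=3$. Weak solutions with $(u,\partial_tu)\in C_t(H^s\times H^{s-1})$ are unique if $s>\frac12$. For every $s<\frac12$ there are $q>3$ and a non-zero weak solution, with compact support in $(0,T)\times\R^3$, such that
\[
u\in C_t(L^q\cap H^s),\qquad\partial_tu\in C_tH^{s-1}.
\]
Its norm in the critical space $C_tL^3_x$ can be made arbitrarily small.
\end{Corollary}

\subsection{Comments on main results.}

{\bf (1) The defocusing equation.} The solutions of Corollary \ref{strong} start from zero data and return to zero, with no force. Their nonlinearity belongs to $C_tL^1_x$, so it needs no generalized interpretation. Since $\Omega$ may be arbitrarily small, they also give solutions on tori and in domains. For $d\ge4$ the energy-critical power $p=\frac{d+2}{d-2}$ is covered.

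{\bf (2) Non-uniqueness in sub-critical spaces.} By \eqref{crit}, $p\ge q_c$ exactly when $p\le\frac d{d-2}$. The space $C_tL^q_x$ of Corollary \ref{strong} is therefore sub-critical if $d=3$ and $2<p\le3$, and if $d\ge5$ and $1<p\le\frac d{d-2}$. This differs from the results of \cite{CL2,DL} on the Navier-Stokes equations, where the non-uniqueness stops at the critical line.

{\bf (3) What is not proved.} We make no claim about solutions of finite energy. The restriction $p<4$ makes $|W|^p$ integrable near the foci, and it excludes the 3D quintic equation. The cases $d=2$, and $d=4$ with $p\le2$, are not treated. For the 3D cubic equation we do not decide the endpoint $s=\frac12$. Our exponent $q$ is only slightly larger than $3$, while uniqueness holds for $q\ge4$.

Section \ref{S2} states the iteration step. The perturbation is built in Section \ref{S3} and the new error is estimated in Section \ref{S4}. Section \ref{S5} gives the Sobolev regularity, and Section \ref{S6} contains the proofs of the main results. The uniqueness theorem is in Appendix \ref{SA}.

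\section{Main iteration}\label{S2}

The error of an approximate solution $u$ is the function $F=\Box u+N(u)$, which we measure in $C_tL^1_x$. The first proposition cancels a smooth error up to a small remainder. All its bounds are powers of one parameter $\Lambda$, and none depends on the length of the temporal support.

\begin{Proposition}\label{P1}(Main iteration)
Let $(d,p)\in\mathcal A_1\cup\mathcal A_2$. There are $M,K,\Lambda_0\ge1$ such that the following holds. Let $\Lambda\ge\Lambda_0$ and let $F\in C_c^\infty(\R\times B_\Lambda)$ satisfy $\|F\|_{C^3}\le\Lambda$. Then there is $w\in C_c^\infty(\R^{1+d})$, supported within distance $\Lambda^{-1}$ of $\supp F$, such that
\begin{align}
&\|F+\Box w+N(w)\|_{C_tL^1}+\|w\|_{C_tL^1}\le\Lambda^{-1},\label{I1}\\
&\|w(t)\|_{L^p}^p\le M\big(\|F(t)\|_{L^1}+\Lambda^{-1}\big)\quad\text{for every }t,\label{I2}\\
&\|w\|_{C^3}\le\Lambda^K.\label{I3}
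\end{align}
\end{Proposition}

\begin{Proposition}\label{P2}(Iteration with Sobolev regularity)
Assume in addition that $p\ge\frac d{d-2}$ and $1\le a<\frac{2p}{p+1}$. After enlarging $M,K,\Lambda_0$ in terms of $a$, one can also require
\begin{equation}\label{I4}
\|w\|_{C_tL^a}+\|\partial w\|_{C_tL^a}\le\Lambda^{-1}.
\end{equation}
\end{Proposition}

From now on $k=1$ in the regime $\mathcal A_1$ and $k=2$ in the regime $\mathcal A_2$. In both cases
\[
2k+1\le d,\qquad \frac2k<p<2+\frac2k .
\]
Hence the numbers
\[
\kappa:=\frac12\Big(\frac k2-\frac1p\Big),\qquad\gamma:=\frac12\min\Big\{1,\ 1+k-\frac{kp}2\Big\}
\]
belong to $(0,\frac12]$. We also set $A:=5(d+9)$.

\section{Building blocks and perturbations}\label{S3}

The building blocks depend on two parameters,
\begin{equation}\label{range}
0<\delta<\tfrac1{32},\qquad\tau\ge\delta^{-A}.
\end{equation}
We put $\nu:=\delta^{-5}$, so that $\delta^{-1}\le\nu\le\tau$.

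\subsection{Temporal building blocks.}
Fix $0\le g\in C_c^\infty(-1,1)$ such that $g^p$ is smooth and $\int g^p=1$. A multiple of the usual exponential bump will do. Define
\[
g_\tau(s):=\tau^{1/p}g(\tau s),\qquad h(s):=\int_{-\infty}^s\big(g_\tau^p-g_\nu^p\big).
\]
Then $\|g_\tau\|_{L^p}=1$ and
\begin{equation}\label{gest}
\|g_\tau\|_{L^1}\lesssim\tau^{\frac1p-1},\qquad\|g_\tau'\|_{L^1}\lesssim\tau^{\frac1p}.
\end{equation}
The function $h$ is supported in $(-\nu^{-1},\nu^{-1})$, and
\begin{equation}\label{hest}
|h|\le1,\qquad\|h\|_{L^1}\le2\nu^{-1},\qquad\|h'\|_{L^1}\le2,\qquad|h^{(j)}|\lesssim_j\tau^j .
\end{equation}

\subsection{Spatial building blocks.}
Write $x=(x_1,y,z,x')\in\R\times\R^k\times\R^k\times\R^{d-2k-1}$ and $\sigma:=t+x_1$. On the slab $0<\sigma<1$ define
\[
m:=\sigma(1-\sigma),\qquad\eta:=\frac y\sigma,\qquad\zeta:=\frac z{1-\sigma},\qquad\omega:=(\eta,\zeta,x')\in\R^{d-1},
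\]
and the retarded time
\[
\phi:=t-x_1-\frac{|y|^2}\sigma+\frac{|z|^2}{1-\sigma}.
\]
In terms of $(t,\sigma,\omega)$,
\begin{equation}\label{phi}
\phi=2t-\sigma-\sigma|\eta|^2+(1-\sigma)|\zeta|^2 .
\end{equation}
Thus $(\sigma,\phi,\omega)$ are global coordinates on the slab, and
\begin{equation}\label{jac}
dt\,dx=\tfrac12m^k\,d\sigma\,d\phi\,d\omega .
\end{equation}
The beam is the bounded set
\[
\mathcal B:=\{0<\sigma<1,\ |\phi|<1,\ \omega\in(1,2)^{d-1}\}.
\]
Its rays are the lines on which $\phi$ and $\omega$ are constant. They focus in $y$ at $\sigma=0$ and in $z$ at $\sigma=1$. The components of $\partial\phi$ are polynomials in $\eta,\zeta$, and on $\mathcal B$
\begin{equation}\label{der}
|\partial^j\omega|\lesssim_jm^{-j},\qquad|\partial^j\phi|\lesssim_jm^{1-j},\qquad j\ge1 .
\end{equation}

\begin{Lemma}\label{beam}(Properties of the beam)

$(i)$ Let $c,\beta,G$ be smooth and $U=m^{-k/2}c(\sigma)\beta(\omega)$. Then, on the slab,
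\begin{equation}\label{wkb}
\Box\big(U\,G(\phi)\big)=4m^{-k/2}c'(\sigma)\beta(\omega)G'(\phi)+G(\phi)\,\Box U .
\end{equation}

$(ii)$ For every Borel function $H\ge0$ and every $t\in\R$,
\begin{equation}\label{slice}
\int_{\{x:\,(t,x)\in\mathcal B\}}H(\sigma,\phi)\,dx\lesssim\int_0^1\!\!\int_{-1}^1H(\sigma,\phi)\,m^k\,d\phi\,d\sigma .
\end{equation}
\end{Lemma}

\noindent{\bf Proof.} $(i)$ Use the linear coordinates $(\sigma,\theta,y,z,x')$ with $\theta=t-x_1$. In them $\Box=4\partial_\sigma\partial_\theta-\Delta_{y,z,x'}$, and
\[
\partial_\theta\phi=1,\qquad\partial_\sigma\phi=|\eta|^2+|\zeta|^2,\qquad\nabla_y\phi=-2\eta,\qquad\nabla_z\phi=2\zeta .
\]
For any function $f$ it follows that
\[
\langle\partial\phi,\partial f\rangle=2\big(\partial_\sigma+(|\eta|^2+|\zeta|^2)\partial_\theta+\eta\cdot\nabla_y-\zeta\cdot\nabla_z\big)f .
\]
This expression equals $2$ for $f=\sigma$, and it vanishes for $f=\phi$ and for the components of $\omega$. Moreover,
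\[
\Box\phi=\frac{2k}\sigma-\frac{2k}{1-\sigma}=2k\,\frac{m'}m .
\]
So the coefficient of $G''$ in $\Box(UG(\phi))$ is zero, and the coefficient of $G'$ is
\[
2\langle\partial\phi,\partial U\rangle+U\Box\phi=\Big(4(m^{-k/2}c)'+2k\frac{m'}m\,m^{-k/2}c\Big)\beta=4m^{-k/2}c'\beta .
\]

$(ii)$ At fixed $t$ we have $dx=m^k\,d\sigma\,d\omega$, and $\phi$ is given by \eqref{phi}. If $\sigma\ge\frac12$, then $\partial_{\eta_1}\phi=-2\sigma\eta_1\le-1$, and we replace the integration variable $\eta_1$ by $\phi$. If $\sigma<\frac12$, then $\partial_{\zeta_1}\phi=2(1-\sigma)\zeta_1\ge1$, and we replace $\zeta_1$ by $\phi$. The other components of $\omega$ range over a unit cube. \done

Part $(ii)$ reflects the fact that different rays reach a focus at different times. It is the reason why all our estimates are uniform in $t$.

Fix a non-zero $0\le b\in C_c^\infty((1,2)^{d-1})$ such that $b^p$ is smooth. Fix a smooth non-decreasing $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$, and put $\chi_r(\sigma):=\chi(m/r)$. Then $|\chi_r^{(j)}|\lesssim_jm^{-j}$ and $\int_0^1|\chi_r'|\,d\sigma\le2$, and $\chi_r'$ is supported where $r\le m\le2r$. The pulse is
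\[
W:=m^{-k/2}\chi_{1/\tau}(\sigma)\,b(\omega)\,g_\tau(\phi)\in C_c^\infty(\mathcal B),\qquad W\ge0 .
\]
By the choice of $\gamma$,
\begin{equation}\label{mint}
\int_0^1m^{k-\frac{kp}2-\gamma}\,d\sigma<\infty .
\end{equation}

\begin{Lemma}\label{pulse}(Estimates of the pulse)
\[
\|W\|_{C_tL^p}\lesssim1,\qquad\|W\|_{C_tL^1}+\|\Box W\|_{C_tL^1}\lesssim\tau^{-\kappa},\qquad\|W\|_{C^3}\lesssim\tau^5 .
\]
\end{Lemma}

\noindent{\bf Proof.} The first bound follows from \eqref{slice} and \eqref{mint}. By \eqref{slice} and \eqref{gest}, $\|W\|_{C_tL^1}\lesssim\tau^{1/p-1}\le\tau^{-\kappa}$. The amplitude $U=m^{-k/2}\chi_{1/\tau}b$ satisfies $|\Box U|\lesssim m^{-k/2-2}$ by \eqref{der}. Hence \eqref{wkb}, \eqref{slice} and \eqref{gest} give
\[
\|\Box W\|_{C_tL^1}\lesssim\tau^{\frac1p}\int_0^1m^{\frac k2}|\chi_{1/\tau}'|\,d\sigma+\tau^{\frac1p-1}\int_{\{m\ge1/\tau\}}m^{\frac k2-2}\,d\sigma\lesssim\tau^{\frac1p-\frac k2}\log\tau\lesssim\tau^{-\kappa},
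\]
where we used $k\le2$. Finally, $m\ge\tau^{-1}$ on the support of $W$. So $|W|\lesssim\tau^2$, and each derivative costs at most a factor $\tau$. \done

\subsection{Temporal corrector.}
Fix $R$ so large that $\overline{\mathcal B}$ lies in the interior of
\[
Q:=[-2^{-1/4}R,2^{-1/4}R)\times[-R,R)^d .
\]
This box is a fundamental domain of the lattice $\Gamma:=2^{3/4}R\,\Z\times2R\,\Z^d$. If $f$ is supported in $Q$, we write $f_\#$ for its $\Gamma$-periodic extension. For periodic $f$ we set $\|f\|_\#:=\sup_t\|f(t)\|_{L^1([-R,R)^d)}$.

The next lemma says that $W_\#^p$ is almost a constant, modulo the range of $\Box$. The important point is that the first two bounds in \eqref{psi} do not depend on $\tau$.

\begin{Lemma}\label{corr}(Estimates of the corrector)
There are a number $\bar S\sim1$ and a smooth real $\Gamma$-periodic function $\Psi$ such that
\begin{gather}
\|W_\#^p-\bar S-\Box\Psi\|_\#\lesssim\delta^\gamma,\label{cell}\\
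\|\Psi\|_{L^\infty}\lesssim\delta^{-A},\qquad\|\partial\Psi\|_\#\lesssim\delta^{-A},\qquad\|\Psi\|_{C^3}\lesssim\tau^5 .\label{psi}
\end{gather}
\end{Lemma}

\noindent{\bf Proof.} {\bf Step 1:} Truncation near the foci.

Let $f:=m^{-kp/2}\chi_{2\delta}(\sigma)b^p(\omega)$. The functions $W^p$ and $f\,g_\tau^p(\phi)$ agree where $m\ge4\delta$. By \eqref{slice} and \eqref{mint},
\begin{equation}\label{st1}
\|W^p-f\,g_\tau^p(\phi)\|_{C_tL^1}\lesssim\int_{\{m\le4\delta\}}m^{k-\frac{kp}2}\,d\sigma\lesssim\delta^\gamma .
\end{equation}

{\bf Step 2:} Reduction of the concentration from $\tau$ to $\nu$.

Define
\[
J(\sigma):=\frac14\int_{1/2}^\sigma m^{\frac k2-\frac{kp}2}\chi_{2\delta}\,d\sigma',\qquad U_1:=m^{-k/2}\chi_\delta\,J\,b^p,\qquad\Psi_1:=U_1\,h(\phi)\in C_c^\infty(\mathcal B).
\]
Since $\gamma\le\frac k2$, \eqref{mint} gives
\begin{equation}\label{J}
\delta^{\frac k2}|J|\le\int_{\{m\ge\delta\}}\Big(\frac\delta m\Big)^{\frac k2}m^{k-\frac{kp}2}\,d\sigma\lesssim\delta^\gamma .
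\end{equation}
For $j\ge1$ we have $|J^{(j)}|\lesssim_jm^{\frac k2-\frac{kp}2+1-j}\le m^{-\frac k2-j}$. As $m\ge\delta$ on the support of $U_1$, it follows that $|\partial^jU_1|\lesssim_j\delta^{-2-j}$. Together with \eqref{hest}, \eqref{der} and \eqref{slice}, this yields
\begin{equation}\label{psi1}
\|\Psi_1\|_{L^\infty}\lesssim\delta^{-2},\qquad\|\partial\Psi_1\|_{C_tL^1}\lesssim\delta^{-3},\qquad\|\Psi_1\|_{C^3}\lesssim\delta^{-2}\tau^3 .
\end{equation}
Since $\chi_\delta=1$ on the support of $J'$, the identity \eqref{wkb} reads
\[
\Box\Psi_1=f\,h'(\phi)+4m^{-k/2}\chi_\delta'\,J\,b^p\,h'(\phi)+h(\phi)\,\Box U_1 .
\]
By \eqref{slice}, \eqref{hest} and \eqref{J}, the second term on the right is $O(\delta^\gamma)$ in $C_tL^1$, and the third is $O(\nu^{-1}\delta^{-4})=O(\delta)$. Set $S:=f\,g_\nu^p(\phi)$. Since $h'=g_\tau^p-g_\nu^p$, we deduce from \eqref{st1} that
\begin{equation}\label{st2}
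\|W^p-S-\Box\Psi_1\|_{C_tL^1}\lesssim\delta^\gamma .
\end{equation}

{\bf Step 3:} Removal of the non-zero Fourier modes of $S$.

The function $S\in C_c^\infty(\mathcal B)$ does not depend on $\tau$. Since $kp\le4$,
\[
\|S\|_{C^{d+7}}\lesssim\delta^{-2}\nu^{d+8}\le\delta^{-A}.
\]
By \eqref{jac} and \eqref{mint}, its mean over $Q$ is
\[
\bar S=\frac1{2|Q|}\int b^p\,d\omega\int_0^1m^{k-\frac{kp}2}\chi_{2\delta}\,d\sigma\sim1 .
\]
The characters of $\R^{1+d}/\Gamma$ are $\exp\big(i\pi(2^{1/4}jt+\xi\cdot x)/R\big)$ with $(j,\xi)\in\Z^{1+d}$. The operator $\Box$ multiplies them by $(\pi/R)^2(|\xi|^2-\sqrt2j^2)$. If $(j,\xi)\ne0$, then $|\xi|^4-2j^4$ is a non-zero integer, and therefore
\[
\big||\xi|^2-\sqrt2j^2\big|\ge\big(|\xi|^2+\sqrt2j^2\big)^{-1}.
\]
Dividing the Fourier coefficients by these eigenvalues, we obtain a smooth real periodic $\Psi_2$ with $\Box\Psi_2=S_\#-\bar S$ and
\[
\|\Psi_2\|_{C^3}\lesssim\|S\|_{C^{d+7}}\sum_{(j,\xi)\ne0}|(j,\xi)|^{-d-2}\lesssim\delta^{-A}.
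\]
By \eqref{range}, \eqref{psi1} and \eqref{st2}, the function $\Psi:=(\Psi_1)_\#+\Psi_2$ has the required properties. \done

We now divide $W$ by $\bar S^{1/p}$ and $\Psi$ by $\bar S$. Lemmas \ref{pulse} and \ref{corr} then hold with $\bar S=1$.

\subsection{Perturbations.}
Let $F$ and $\Lambda$ be as in Proposition \ref{P1}. We choose
\begin{equation}\label{par}
\delta:=\Lambda^{-(d+3)/\gamma},\qquad\ell:=\delta^A\Lambda^{-2d-4},\qquad\tau:=\ell^{-3/\kappa}.
\end{equation}
These values satisfy \eqref{range} when $\Lambda_0$ is large.

Let $F_\ell$ be the function equal to $F(\ell n)$ on the cell $\ell(n+Q)$, for each $n\in\Gamma$. Let $c_n\in\R$ solve $N(c_n)=-F(\ell n)$. This is possible for either sign of $\mu$, and $|c_n|\le\Lambda$. The principal part, the temporal corrector and the full perturbation are
\[
w^{(p)}(Z):=\sum_{n\in\Gamma}c_nW(Z/\ell-n),\qquad w^{(o)}(Z):=\ell^2F(Z)\Psi(Z/\ell),\qquad w:=w^{(p)}+w^{(o)} .
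\]
The terms of $w^{(p)}$ have disjoint supports and $W\ge0$, so
\begin{equation}\label{Nw}
N(w^{(p)})=-F_\ell\,W_\#^p(Z/\ell).
\end{equation}
Both $w$ and $F_\ell$ are supported within distance $C\ell\le\Lambda^{-1}$ of $\supp F$, and hence in $\R\times B_{2\Lambda}$. We also have
\begin{equation}\label{count}
|F-F_\ell|\lesssim\Lambda\ell,\qquad\sup_t\int_{B_{2\Lambda}}|H(Z/\ell)|\,dx\lesssim\Lambda^d\|H\|_\#\quad\text{for periodic }H .
\end{equation}

\begin{Lemma}\label{pert}(Estimates of perturbations) For every $t$,
\begin{gather}
\|w^{(p)}(t)\|_{L^p}^p\lesssim\|F(t)\|_{L^1}+\Lambda^{-2}\lesssim\Lambda^{d+1},\label{w1}\\
\|w^{(p)}\|_{C_tL^1}+\|\Box w^{(p)}\|_{C_tL^1}\lesssim\Lambda^{-2},\label{w2}\\
\|w^{(o)}\|_{C_tL^1}+\|w^{(o)}\|_{C_tL^p}\lesssim\Lambda^{-d-3},\qquad\|w\|_{C^3}\lesssim\Lambda\ell^{-3}\tau^5 .\label{w3}
\end{gather}
\end{Lemma}

\noindent{\bf Proof.} The function $F_\ell(t,\cdot)$ is constant on each spatial cell. By \eqref{Nw}, Lemma \ref{pulse} and \eqref{count},
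\[
\|w^{(p)}(t)\|_{L^p}^p\lesssim\|F_\ell(t)\|_{L^1}\lesssim\|F(t)\|_{L^1}+\Lambda^{d+1}\ell .
\]
By Lemma \ref{pulse} and \eqref{count}, the left side of \eqref{w2} is $\lesssim\Lambda^{d+1}\ell^{-2}\tau^{-\kappa}=\Lambda^{d+1}\ell$. Since $\Lambda^{d+1}\ell\le\Lambda^{-2}$, this proves \eqref{w1} and \eqref{w2}. Next, \eqref{psi} gives $|w^{(o)}|\lesssim\Lambda\ell^2\delta^{-A}\le\Lambda^{-2d-3}$, and we integrate over $B_\Lambda$. The $C^3$ bound follows from those of $W$, $\Psi$ and $F$. \done

\section{Estimates of the new error}\label{S4}

\subsection{Decomposition of the error.}
By \eqref{Nw} and the Leibniz rule,
\[
F+\Box w+N(w)=F_{\rm lin}+F_{\rm osc}+F_{\rm cor},
\]
where
\begin{align*}
F_{\rm lin}&:=\Box w^{(p)}+2\ell\,\langle\partial F,(\partial\Psi)(Z/\ell)\rangle+\ell^2\,\Psi(Z/\ell)\,\Box F,\\
F_{\rm osc}&:=F\cdot\big(1+\Box\Psi-W_\#^p\big)(Z/\ell)+(F-F_\ell)\,W_\#^p(Z/\ell),\\
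F_{\rm cor}&:=N(w^{(p)}+w^{(o)})-N(w^{(p)}).
\end{align*}

\subsection{$C_tL^1_x$-decay of the error.}

\noindent{\bf (i) Linear error.} By \eqref{w2}, \eqref{psi}, \eqref{count} and \eqref{par},
\[
\|F_{\rm lin}\|_{C_tL^1}\lesssim\Lambda^{-2}+\Lambda^{d+1}\ell\,\delta^{-A}\lesssim\Lambda^{-2}.
\]

\noindent{\bf (ii) Oscillation error.} By \eqref{cell}, \eqref{count} and Lemma \ref{pulse},
\[
\|F_{\rm osc}\|_{C_tL^1}\lesssim\Lambda^{d+1}(\delta^\gamma+\ell)\lesssim\Lambda^{-2}.
\]

\noindent{\bf (iii) Corrector error.} By \eqref{el1}, H\"older's inequality, \eqref{w1} and \eqref{w3},
\[
\|F_{\rm cor}\|_{C_tL^1}\lesssim\|w^{(o)}\|_{C_tL^p}\big(\|w^{(p)}\|_{C_tL^p}+\|w^{(o)}\|_{C_tL^p}\big)^{p-1}\lesssim\Lambda^{-d-3}\Lambda^{d+1}=\Lambda^{-2}.
\]

For $\Lambda_0$ large, these three bounds and Lemma \ref{pert} give \eqref{I1}. The estimate \eqref{I2} follows from \eqref{w1} and \eqref{w3}. Since $\ell$ and $\tau$ are fixed powers of $\Lambda$, \eqref{w3} also gives \eqref{I3}. This proves Proposition \ref{P1}. \done

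\section{Concentrating the error when $p\ge\frac d{d-2}$}\label{S5}

The pulses are not small in $W^{1,a}$. To prove Proposition \ref{P2}, we first move the error into thin tubes parallel to the time axis. We then apply Proposition \ref{P1} at the scale of each tube, and the smallness comes from the scaling. In this section $M$ and $K$ denote the constants of Proposition \ref{P1}.

\subsection{Parameters.}
Put
\[
\alpha:=\frac2{p-1},\qquad\beta_0:=d-2-\alpha=d-\alpha p,\qquad\beta_1:=2+\alpha-a(1+\alpha).
\]
The assumptions on $p$ and $a$ say that $\beta_0\ge0$ and $\beta_1>0$. Note also that $a<2$. Set
\[
\varepsilon:=\Lambda^{-d(d+4)-\frac{5d+17}{p-1}},\qquad\Lambda_1:=\varepsilon^{-1}\Lambda^{d+2},\qquad\rho:=\Lambda^{-K_1}.
\]
The tubes will have radius $\rho$. Their spacing $\ell$, which is unrelated to the one in \eqref{par}, and the ratio $r$ are defined by
\[
\ell^d:=\varepsilon\rho^{\beta_0},\qquad r:=\rho/\ell .
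\]
Then $\ell\le\Lambda^{-d-4}$ and $r^d=\varepsilon^{-1}\rho^{2+\alpha}$. Since $\varepsilon$ and $\Lambda_1$ do not depend on $K_1$, we can fix $K_1=K_1(d,p,a)$ so large that, for all $\Lambda\ge2$,
\begin{equation}\label{K1}
r\le\tfrac18,\qquad\Lambda_1^{2K+1}\rho^{\beta_1}\le\Lambda^{-4}.
\end{equation}
For large $\Lambda$ we also have $\log(1/r)\le K_1\log\Lambda\le\Lambda$.

\subsection{Concentration corrector.}
Fix $0\le\psi\in C_c^\infty(B_1)$ with $\int\psi=1$. Let $\Phi$ be the $\Z^d$-periodic solution with mean zero of
\[
-\Delta\Phi=\sum_{n\in\Z^d}r^{-d}\psi\Big(\frac{x-n}r\Big)-1 .
\]
It is a mollification at scale $r$ of the Green function of the torus. Near the origin that function is a multiple of $|x|^{2-d}$ plus a smooth function, and it is smooth away from $\Z^d$. Hence, for $x\in[-\frac12,\frac12]^d$,
\begin{equation}\label{green}
|\Phi(x)|\lesssim(r+|x|)^{2-d},\qquad|\nabla\Phi(x)|\lesssim(r+|x|)^{1-d},\qquad\|\Phi\|_{C^3}\lesssim r^{-d-3}.
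\end{equation}
Define
\[
w^{(c)}:=\ell^2F\,\Phi(x/\ell),\qquad F_j:=r^{-d}\psi\Big(\frac{x-j}\rho\Big)F\quad(j\in\ell\Z^d).
\]
Then
\[
F+\Box w^{(c)}-\sum_jF_j=\ell^2\Phi(x/\ell)\Box F-2\ell\,\nabla F\cdot(\nabla\Phi)(x/\ell).
\]
By \eqref{green}, $\Phi$ and $\nabla\Phi$ are bounded in $L^1$ of the torus, uniformly in $r$. So
\begin{equation}\label{c1}
\Big\|F+\Box w^{(c)}-\sum_jF_j\Big\|_{C_tL^1}+\|w^{(c)}\|_{C_tL^1}\lesssim\Lambda^{d+1}\ell\le\Lambda^{-2}.
\end{equation}
Since $F$ oscillates by $O(\Lambda\ell)$ on a cube of side $\ell$, we also have
\begin{equation}\label{c2}
\sum_j\|F_j(t)\|_{L^1}\le\|F(t)\|_{L^1}+C\Lambda^{-2}.
\end{equation}

Next, $(d-2)p-d=\beta_0(p-1)\ge0$ and $\ell^{2p}r^{-\beta_0(p-1)}=\varepsilon^{p-1}$. Thus \eqref{green} and $p<4$ give
\begin{equation}\label{c3}
\|w^{(c)}\|_{C_tL^p}^p\lesssim\Lambda^{d+p}\varepsilon^{p-1}\log(1/r)\le\Lambda^{-4(d+3)},\qquad\text{so}\quad\|w^{(c)}\|_{C_tL^p}\lesssim\Lambda^{-d-3}.
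\end{equation}
Similarly, $\ell^ar^{d-(d-1)a}=\varepsilon^{a-1}\rho^{\beta_1}\le\rho^{\beta_1}$. By \eqref{green} and \eqref{K1},
\begin{equation}\label{c4}
\|w^{(c)}\|_{C_tL^a}^a+\|\partial w^{(c)}\|_{C_tL^a}^a\lesssim\Lambda^{d+a}\big(\ell^a+\rho^{\beta_1}\big)\log(1/r)\lesssim\Lambda^{-2a}.
\end{equation}

\subsection{Estimates of the perturbation.}
The rescaled errors
\[
\widetilde F_j(t,x):=\rho^{\alpha+2}F_j(\rho t,j+\rho x)=\varepsilon\,\psi(x)F(\rho t,j+\rho x)
\]
belong to $C_c^\infty(\R\times B_1)$, and $\|\widetilde F_j\|_{C^3}\le C\varepsilon\Lambda\le\Lambda_1$. Proposition \ref{P1}, with the parameter $\Lambda_1$, provides perturbations $\widetilde w_j$ supported in $\R\times B_2$. We take $\widetilde w_j=0$ if $F_j=0$. Set
\[
w_j(t,x):=\rho^{-\alpha}\widetilde w_j\Big(\frac t\rho,\frac{x-j}\rho\Big),\qquad w^{(p)}:=\sum_jw_j,\qquad w:=w^{(p)}+w^{(c)} .
\]
Since $r\le\frac18$, the $w_j$ have disjoint supports, so $N(w^{(p)})=\sum_jN(w_j)$. The function $w$ is supported within distance $\Lambda^{-1}$ of $\supp F$.

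The number of non-zero $w_j$ is $\lesssim\Lambda^d\ell^{-d}=\Lambda^{-2}\Lambda_1\rho^{-\beta_0}$. Undoing the scaling multiplies the $L^1_x$ norm of an error, and the $p$-th power of the $L^p_x$ norm of a perturbation, by $\rho^{\beta_0}$. It multiplies the $L^1_x$ norm of a perturbation by $\rho^{\beta_0+2}$. Summing \eqref{I1} and \eqref{I2} over $j$ and using \eqref{c2}, we obtain
\begin{gather}
\Big\|\sum_jF_j+\Box w^{(p)}+N(w^{(p)})\Big\|_{C_tL^1}+\|w^{(p)}\|_{C_tL^1}\lesssim\Lambda^{-2},\label{c5}\\
\|w^{(p)}(t)\|_{L^p}^p\lesssim\|F(t)\|_{L^1}+\Lambda^{-2}\lesssim\Lambda^{d+1}.\label{c6}
\end{gather}
From \eqref{I3}, the identity $d-a(1+\alpha)-\beta_0=\beta_1$ and \eqref{K1},
\begin{equation}\label{c7}
\|w^{(p)}\|_{C_tL^a}^a+\|\partial w^{(p)}\|_{C_tL^a}^a\lesssim\Lambda_1\rho^{-\beta_0}\cdot\rho^{d-a(1+\alpha)}\Lambda_1^{aK}\le\Lambda^{-4}.
\end{equation}
By \eqref{el1}, \eqref{c3} and \eqref{c6}, $\|N(w)-N(w^{(p)})\|_{C_tL^1}\lesssim\Lambda^{-2}$.

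For large $\Lambda$, this last bound, \eqref{c1} and \eqref{c5} prove \eqref{I1}. The estimate \eqref{I2} follows from \eqref{c3} and \eqref{c6}, and \eqref{I4} from \eqref{c4} and \eqref{c7}. Finally,
\[
\|w\|_{C^3}\lesssim\rho^{-\alpha-3}\Lambda_1^K+\Lambda\ell^{-1}r^{-d-3},
\]
which is bounded by a fixed power of $\Lambda$. This proves Proposition \ref{P2}. \done

\section{Proof of main results}\label{S6}

\noindent{\bf Proof of Theorem \ref{main}.} We use Proposition \ref{P2} if $p\ge\frac d{d-2}$ and Proposition \ref{P1} otherwise, with the corresponding constants $M$ and $K$. In this proof the implicit constants may also depend on $\bar u$, $\varphi$ and $\Omega$. They do not depend on the step $n$, nor on the number $\epsilon$ below. Put
\[
\vartheta:=\min\Big\{p-1,\frac1{p-1}\Big\}\le1,\qquad D:=\frac{d+4}\vartheta .
\]
Let $\epsilon\in(0,1)$ be so small that the closed $4\epsilon$-neighbourhood of $\supp\varphi$ lies in $\Omega$.

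{\bf Step 1:} The inductive estimates.

Starting from $v_0:=\varphi$, we construct functions $v_{n+1}=v_n+w_{n+1}\in C_c^\infty(\Omega)$ with errors
\[
F_n:=\Box v_n+N(\bar u+v_n)-N(\bar u).
\]
Each $F_n$ is supported in $\supp v_n$. It does not change if $\bar u$ is multiplied by a cut-off in $C_c^\infty((0,T)\times\R^d)$ equal to one on $\Omega$. We make this replacement in the estimates. Then $u_n:=\bar u+v_n\in C_tL^p$ and $F_n\in C_tL^1$ are supported in a fixed compact set.

We shall choose scales $r_n>0$ such that $w_{n+1}$ is supported within distance $2r_n$ of $\supp v_n$, and
\begin{gather}
r_n\le\epsilon2^{-n},\qquad\|F_{n+1}\|_{C_tL^1}\le\epsilon2^{-n},\label{ind1}\\
\|w_{n+1}\|_{C_tL^1}\le r_n^D,\qquad\|w_{n+1}\|_{C_tL^p}^p\le M\big(\|F_n\|_{C_tL^1}+r_n\big),\qquad\|w_{n+1}\|_{C^3}\le r_n^{-DK}.\label{ind2}
\end{gather}
If $p\ge\frac d{d-2}$, we also require that the $C_tL^a$ norms of $w_{n+1}$ and $\partial w_{n+1}$ are at most $r_n$.

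Suppose that this has been done for all smaller indices. Then $\|F_n\|_{C_tL^1}+\|u_n\|_{C_tL^p}\lesssim1$. Denote by $f^r$ the space-time mollification of $f$ with a non-negative kernel supported in the ball of radius $r$. We have
\[
\|F_n^r\|_{C_tL^1}\le\|F_n\|_{C_tL^1},\qquad\|F_n^r\|_{C^3}\lesssim r^{-d-3},\qquad\|u_n^r\|_{L^\infty}\lesssim r^{-d/p},
\]
and
\[
e_n(r):=\|F_n-F_n^r\|_{C_tL^1}+\|u_n-u_n^r\|_{C_tL^p}\longrightarrow0\quad\text{as }r\to0 .
\]
For every $r$ below a threshold independent of $n$, the proposition applies to $F_n^r$ with $\Lambda=r^{-D}$. It gives a perturbation $w$ which satisfies \eqref{ind2}, the support condition and the $L^a$ bounds, with $r$ in place of $r_n$. The error of $v_n+w$ is
\[
F_{n+1}=(F_n-F_n^r)+\big(F_n^r+\Box w+N(w)\big)+\big(N(u_n+w)-N(u_n)-N(w)\big).
\]
We claim that
\[
\sup_t\int|w|^{p-1}\,dx\lesssim\|w\|_{C_tL^1}^\vartheta .
\]
For $p\le2$ this is H\"older's inequality on a bounded set. For $p>2$ it follows by interpolating between $L^1$ and $L^p$, since $\|w\|_{C_tL^p}\lesssim1$. Now apply \eqref{el2}, split $u_n=u_n^r+(u_n-u_n^r)$, and use H\"older's inequality. The $C_tL^1$ norm of the last term in $F_{n+1}$ is then
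\[
\lesssim e_n(r)^{p-1}+e_n(r)+r^{-d}r^{D\vartheta}.
\]
Since $e_n(r)\lesssim1$ and $D\vartheta=d+4$, we conclude that
\begin{equation}\label{new}
\|F_{n+1}\|_{C_tL^1}\lesssim e_n(r)^\vartheta+r .
\end{equation}
So \eqref{ind1} holds for a sufficiently small $r=r_n$, and we set $w_{n+1}:=w$.

{\bf Step 2:} Passage to the limit.

By \eqref{ind1} and \eqref{ind2}, $v_n$ converges in $C_tL^p$ to a function $v$ with compact support in $\Omega$. Moreover,
\[
\|v-\varphi\|_{C_tL^1}\le2\epsilon,\qquad\|v-\varphi\|_{C_tL^p}\le\big(M\|F_0\|_{C_tL^1}\big)^{1/p}+C\epsilon^{1/p}.
\]
If $p\ge\frac d{d-2}$, then $v_n$ and $\partial v_n$ also converge in $C_tL^a$, and $\|\partial(v-\varphi)\|_{C_tL^a}\le2\epsilon$. Taking $\epsilon$ small gives $(ii)$ and $(iii)$.

Since $F_n\to0$ in $C_tL^1$, \eqref{el1} shows that
\[
\Box v+N(\bar u+v)-N(\bar u)=0\quad\text{in }\mathcal D'(\R^{1+d}).
\]
Adding this to the weak formulation for the original $\bar u$ proves $(i)$.

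{\bf Step 3:} Higher integrability.

Let $\bar u$ be locally Lipschitz. Since $N\in C^1$ and $p<4$, the functions $F_n$ and $u_n$ have Lipschitz constants $\lesssim(1+\|v_n\|_{C^3})^4$. Hence $e_n(r)\lesssim(1+\|v_n\|_{C^3})^4\,r$.

In this case we prescribe $r_n:=r_{n-1}^{8DK}$, with $r_0$ small. For $n\ge1$, \eqref{ind2} gives $\|v_n\|_{C^3}\lesssim r_{n-1}^{-DK}$. Therefore $e_n(r_n)\lesssim r_n^{1/2}$ for all $n\ge0$, and \eqref{new} becomes
\[
\|F_{n+1}\|_{C_tL^1}\lesssim r_n^{\vartheta/2}.
\]
If $r_0$ is small enough, this implies \eqref{ind1} for every $n$, so the prescribed scales are admissible in Step 1.

Let $q:=p+\vartheta/(32D^2K^2)$. For $n\ge1$, \eqref{ind2} yields
\[
\|w_{n+1}\|_{C_tL^q}^q\le\|w_{n+1}\|_{C_tL^p}^p\,\|w_{n+1}\|_{L^\infty}^{q-p}\lesssim r_{n-1}^{\vartheta/2}\,r_{n-1}^{-8D^2K^2(q-p)}=r_{n-1}^{\vartheta/4}.
\]
Thus $v_n$ converges in $C_tL^q$, which proves $(iv)$. \done

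\noindent{\bf Proof of Corollary \ref{strong}.} Fix a non-zero $\varphi_*\in C_c^\infty(\Omega)$. For $j\ge1$, apply Theorem \ref{main} with $\varphi=\varphi_*/j$ and $\varepsilon_*=\frac12\|\varphi\|_{C_tL^1}$. By $(ii)$ and \eqref{el1}, the resulting functions $v^{(j)}$ are non-zero and tend to zero in $C_tL^p$. So infinitely many of the solutions $\bar u+v^{(j)}$ are distinct. For the last assertion take $\bar u=0$ and use $(iv)$. \done

\noindent{\bf Proof of Corollary \ref{sharp}.} $(i)$ If $p\le2$, then $2(p-1)\le p$, and Theorem \ref{uniq} $(i)$ applies to every $q>p$. If $2<p<4$, use Corollary \ref{strong}.

$(ii)$ Uniqueness for $s>\frac12$ is Theorem \ref{uniq} $(ii)$. For non-uniqueness we may assume $0<s<\frac12$. Then $a:=6/(5-2s)$ lies in $(\frac65,\frac32)$, and in three dimensions
\[
W^{1,a}\times L^a\hookrightarrow H^s\times H^{s-1}.
\]
Here $p=\frac d{d-2}$ and $\frac{2p}{p+1}=\frac32$. By Theorem \ref{main} $(iii)$ and $(iv)$, the functions $v^{(j)}$ of the previous proof, with $\bar u=0$ and this value of $a$, have all the stated properties. \done

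\appendix
\section{Uniqueness of weak solutions in three dimensions}\label{SA}

The following theorem is proved by standard Strichartz arguments, in the spirit of \cite{LS,Pl}, and we claim no novelty for it. It is included to make the sharpness statements self-contained.

\begin{Theorem}\label{uniq}(Uniqueness of weak solutions)
Let $d=3$ and $\mu=\pm1$. Two weak solutions $u,\tilde u$ with the same data coincide in each of the following cases:

$(i)$ both belong to $L^\infty(0,T;L^q_{\rm loc})$ for some $q>\max\{p,2(p-1)\}$;

$(ii)$ $p=3$, the data lie in $H^s\times H^{s-1}$, and both belong to $L^\infty(0,T;H^s)$, for some $s>\frac12$.
\end{Theorem}

All time norms are taken over $(0,T)$, and constants may depend on $T$ and on the solutions. Let $P_\lambda$, $\lambda=1,2,4,\dots$, be the inhomogeneous Littlewood-Paley projections, and let
\[
\mathcal Kf(t):=\int_0^t\frac{\sin((t-t')|\nabla|)}{|\nabla|}f(t')\,dt' .
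\]
We use two classical estimates in $\R^{1+3}$, for which we refer to \cite{So}:
\begin{equation}\label{class}
\|\mathcal Kf\|_{L^4_{t,x}}\lesssim\|f\|_{L^{4/3}_{t,x}},\qquad\|P_\lambda e^{it|\nabla|}\|_{L^1\to L^\infty}\lesssim\frac{\lambda^3}{1+\lambda|t|}\quad(\lambda\ge2).
\end{equation}
The integral of the last bound over $|t|\le T$ is $O(\lambda^2\log\lambda)$. Young's inequality, the $TT^*$ argument and duality then give
\begin{gather}
\|\mathcal KP_\lambda f\|_{L^2_tL^\infty_x}+\lambda\|\mathcal KP_\lambda f\|_{L^\infty_tL^2_x}\lesssim\lambda\log(2\lambda)\,\|P_\lambda f\|_{L^2_tL^1_x},\label{A1}\\
\|P_\lambda u_{\rm lin}\|_{L^2_tL^\infty_x}\lesssim\lambda^{1-s}\log(2\lambda)\,\|(u_0,u_1)\|_{H^s\times H^{s-1}},\label{A2}
\end{gather}
where $u_{\rm lin}$ is the free wave with data $(u_0,u_1)$. For $\lambda=1$ these follow from Bernstein's inequality.

Distributional solutions of the linear Cauchy problem are unique. Hence every weak solution satisfies $u=u_{\rm lin}-\mathcal KN(u)$, and $v:=u-\tilde u$ satisfies
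\begin{equation}\label{diff}
v=-\mathcal K(Vv),\qquad|V|\lesssim|u|^{p-1}+|\tilde u|^{p-1}.
\end{equation}

\noindent{\bf Proof of Theorem \ref{uniq}.} $(i)$ Interpolate the $L^\infty_tL^2_x$ bound in \eqref{A1} with the energy estimate $\|\mathcal KP_\lambda f\|_{L^\infty_tL^2_x}\lesssim\lambda^{-1}\|f\|_{L^2_{t,x}}$, and sum over $\lambda$. This gives
\begin{equation}\label{A3}
\|\mathcal Kf(t)\|_{L^2}\lesssim\|f\|_{L^2(0,t;L^r)},\qquad1<r\le2 .
\end{equation}
Let $v_R$ be the restriction of $v$ to the cone $|x|<R-t$, extended by zero. By the support property of $\mathcal K$, we have $|v_R|\le|\mathcal K(Vv_R)|$. The function $Vv_R$ has bounded support and belongs to $L^\infty_tL^{q/p}_x$, with $q/p>1$. So \eqref{A3} gives $v_R\in L^\infty_tL^2_x$.

Now take $\frac1r=\frac12+\frac{p-1}q<1$. Then \eqref{A3} and H\"older's inequality yield
\[
\|v_R(t)\|_{L^2}^2\lesssim_R\int_0^t\|v_R(t')\|_{L^2}^2\,dt' .
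\]
By Gronwall's inequality $v_R=0$, and $R$ is arbitrary.

$(ii)$ We may assume $\frac12<s<\frac34$. Call $\beta$ admissible if $\|P_\lambda u\|_{L^2_tL^\infty_x}\lesssim\lambda^\beta$ for all $\lambda$. By Bernstein's inequality, $\frac32-s$ is admissible.

Suppose that $\beta\in[s,\frac32-s]$ is admissible, and note that $\beta<2s$. Expand $u^3$ into dyadic pieces with frequencies $\lambda_1\ge\lambda_2\ge\lambda_3$. Only those with $\lambda_1\gtrsim\lambda$ contribute to $P_\lambda(u^3)$. Placing the two highest frequencies in $L^\infty_tL^2_x$ and the lowest in $L^2_tL^\infty_x$, we get
\[
\|P_\lambda(u^3)\|_{L^2_tL^1_x}\lesssim\sum_{\lambda_1\gtrsim\lambda}\ \sum_{\lambda_3\le\lambda_2\le\lambda_1}\lambda_1^{-s}\lambda_2^{-s}\lambda_3^\beta\lesssim\lambda^{\beta-2s}\log(2\lambda).
\]
By \eqref{A1} and \eqref{A2}, $\|P_\lambda u\|_{L^2_tL^\infty_x}\lesssim\lambda^{\beta+1-2s}\log^2(2\lambda)$. So $\beta-(s-\frac12)$ is admissible.

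After finitely many steps we reach an admissible $\beta<s$. Then
\[
\|P_\lambda u\|_{L^4_{t,x}}^2\le\|P_\lambda u\|_{L^2_tL^\infty_x}\|P_\lambda u\|_{L^\infty_tL^2_x}\lesssim\lambda^{\beta-s}.
\]
Thus $u\in L^4_{t,x}$, and likewise $\tilde u\in L^4_{t,x}$, so that $V\in L^2_{t,x}$. Divide $(0,T)$ into finitely many intervals on which $\|V\|_{L^2_{t,x}}$ is small. By \eqref{diff} and the first estimate in \eqref{class}, $v$ vanishes on each of them in turn. \done

\end{document}
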